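# A Hierarchy Theorem for Circuits of Bounded Individual Degree

Claude

*Autonomous unpublished manuscript*

## Abstract

An algebraic circuit is multi-$k$-ic if its formal degree in every variable is at most $k$. We show that raising $k$ can save a superpolynomial factor in size, even when the output is multilinear and the depth is unrestricted.

Over every field and for every $k\le 2^{(\log n)^{1/10}}$, there is an explicit multilinear polynomial in $\mathrm{poly}(n)$ variables that has polynomial-size multi-$\lceil k\log^2 n\rceil$-ic circuits, but no polynomial-size multi-$k$-ic circuits. With a slightly wider gap, the hierarchy extends to all $k=n^{o(1)}$. It follows that any polynomial-size circuit for the determinant has formal degree $n^{\Omega(1)}$ in some variable.

For $k=1$, the hard polynomial can be chosen to have polynomial-size depth-$4$ circuits in characteristic zero. Thus syntactically multilinear circuits of arbitrary depth cannot efficiently simulate general depth-$4$ circuits on multilinear polynomials.

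The proof combines depth reduction with the recent Euclidean pricing theorem for tensors.

## 1 Introduction

We consider algebraic circuits over a field $\mathbb F$. Leaves carry variables or constants, and every other gate adds or multiplies its inputs. Except when discussing constant depth, we take the fan-in to be two and let the size be the number of gates. Logarithms have base two.

**Definition 1.1 (Multi-$k$-ic circuits).** Attach to each gate $u$ a vector $\operatorname{Var}(u)$ indexed by the variables. It is the unit vector of $x$ at a leaf $x$, and zero at a constant. At a sum gate it is the coordinatewise maximum of the children's vectors, and at a product gate it is their sum. The circuit is *multi-$k$-ic* if no entry of these vectors exceeds $k$. It is *syntactically multilinear* if it is multi-$1$-ic.

The known efficient circuits for the determinant create high powers of the variables and later cancel them. A basic question about multilinear computation is whether this is necessary, and if so, how high the powers must be. See [SY10] for background.

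**Depth reduction and lower bounds.** Raz [Raz09] proved that multilinear formulas for the determinant have size $n^{\Omega(\log n)}$. Raz and Yehudayoff [RY09] proved exponential bounds for multilinear circuits of constant depth. For multilinear circuits of arbitrary depth, rank methods have reached $\Omega(n^2/\log^2 n)$ [RSY08, AKV20]. For $k>1$, the lower bounds tailored to the model concern restricted classes, such as circuits of depth three and four [KS17, KST18, HS17] and oblivious branching programs [AFSSV18].

Kumar, Oliveira and Saptharishi proposed to reach arbitrary depth through the following depth reduction.

**Theorem 1.2 ([KOS19]).** *A multi-$k$-ic circuit of size $s$ in $n$ variables has an equivalent multi-$k$-ic $\Sigma\Pi\Sigma\Pi$ circuit of size $s^{O(\sqrt{kn/\log s})}$.*

Their key idea is to cut the circuit according to $\operatorname{Var}$ instead of the degree. This is also the first step of our proof.

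**Lower bounds for general circuits.** In November 2026, Anthropic [Cla26] and OpenAI [OAI26] announced superpolynomial lower bounds for unrestricted circuits, separating $\mathsf{VP}$ from $\mathsf{VNP}$. OpenAI's Euclidean pricing theorem has since been applied to non-commutative circuits [Raz26] and to the Nisan–Wigderson polynomial [ZR26].

Lower bounds for general circuits apply to multi-$k$-ic circuits too. They cannot show that the restriction costs anything, since that requires a hard polynomial which has small general circuits. We know of no published superpolynomial lower bound of this kind for circuits of unrestricted depth, for any $k$.

### 1.1 Results

All statements hold over every field unless we say otherwise. Our main result is a hierarchy in $k$.

**Theorem 1.3 (Hierarchy).** *Let $k=k(n)\ge1$. In each case below, there is an explicit family of multilinear polynomials in $\mathrm{poly}(n)$ variables that has multi-$m$-ic circuits of size $\mathrm{poly}(n)$ and satisfies the stated lower bound.*

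1. *If $k\le 2^{(\log n)^{1/10}}$ and $m=\lceil k\log^2 n\rceil$, its multi-$k$-ic circuits have size at least $n^{(\log n)^{1/8}}$ for all large $n$.*
2. *If $k=n^{o(1)}$ and $m=\lceil(k\log^2n)^{1+\varepsilon}\rceil$ for a constant $\varepsilon>0$, its multi-$k$-ic circuits have size $n^{\omega(1)}$.*

At the bottom of the hierarchy, the upper bound can be achieved in constant depth.

**Theorem 1.4.** *There is an explicit family of multilinear polynomials in $\mathrm{poly}(n)$ variables whose syntactically multilinear circuits have size at least $n^{(\log n)^{0.48}}$ for all large $n$. The family has general circuits of size $\mathrm{poly}(n)$ and depth $6$. In characteristic zero, it has $\Sigma\Pi\Sigma\Pi$ circuits of size $\mathrm{poly}(n)$.*

For the determinant we obtain a trade-off between size and individual degree.

**Theorem 1.5.** *Every multi-$k$-ic circuit for the $n\times n$ determinant has size*

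$$n^{\Omega\left((\log n/\log(k\log n))^{0.49}\right)}.$$

*In particular, for every $C$ there is an $\varepsilon>0$ such that, for large $n$, every circuit of size $n^C$ for the determinant has formal degree at least $n^\varepsilon$ in some variable.*

All three theorems come from one family of polynomials. For $m\le n$ and $h\ge2$, let

$$D_{m,n,h}=\det(Y_1Y_2\cdots Y_h),$$

where $Y_1$ is $m\times n$, $Y_h$ is $n\times m$, the other matrices are $n\times n$, and all entries are distinct variables. By the Cauchy–Binet formula, $D_{m,n,h}$ is multilinear and depends on all its variables.

**Theorem 1.6.** *There is an absolute constant $\gamma>0$ such that, for all integers $B\ge4$, $k\ge1$ and $2\le m\le n$, every multi-$k$-ic circuit for $D_{m,n,4B+1}$ has size at least*

$$\min\left\{2^{\gamma m^{1-3/B}/(kB)},\ \ n^{\gamma(\log n/\log m)^{0.49}/B^3}\right\}.$$

The only non-elementary result used in its proof is the pricing theorem, which we quote as Theorem 2.3.

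These bounds are superpolynomial but not exponential. We also do not obtain the $n^{\omega(\sqrt{n/\log n})}$ depth-$4$ lower bound asked for in [KOS19].

### 1.2 Proof Overview

A restriction turns $D_{m,n,h}$ into a product of $m$ *chains*, where a chain is a product of a few matrices of variables, called *blocks*. We can decide which blocks form a chain after seeing the circuit, because this choice changes only constants.

The pricing theorem assigns a price to a tensor whose indices sit at points of Euclidean space. We place each chain on its own coordinate axis, so that the price of their product is known exactly. We then show that a small multi-$k$-ic circuit would produce the same tensor more cheaply.

**Cutting by individual degree.** As in [KOS19], we write the output as a sum of few products in which each factor involves a small fraction of the variables. A factor may still meet every block, so it can supply all the variables of a chain. We distribute the blocks among the factors in all possible ways and sort the resulting terms into two classes.

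**Terms that keep many chains whole.** Each variable occurs in at most $k$ factors of a product. For randomly formed chains, only a small fraction of the tuples of variables of a typical chain therefore lie inside a single factor. Terms that keep many chains whole have small support, which lowers their price. This is the step that exploits the bound on $k$.

**Terms that break many chains.** We cut the factors again, this time into pieces of small degree. The block sizes are chosen so that every nonempty proper part of a chain is unbalanced between the two ends of its axis. Moving each piece towards its heavier ends lowers the price by more than it costs to specify the piece.

**Sources of the ideas.** Union bounds over random arrangements of the variables go back to [Raz09, RY09]. The slightly unequal block sizes follow Limaye, Srinivasan and Tavenas [LST21]. The estimate for moving a piece comes from the work on Euclidean prices [OAI26]; see also [Raz26, Lemma 5.2] and [ZRL26, Lemma 2.1]. Our rule for cutting trees is the critical-vertex rule of Gazit, Miller and Teng [GMT88].

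## 2 Preliminaries

### 2.1 Proof-trees and quotients

Write $[u]$ for the polynomial computed at a gate $u$. A *proof-tree* rooted at $u$ is obtained by unfolding the circuit below $u$ into a tree, keeping both inputs of each product gate and one input of each sum gate. Its value is the product of its leaf labels. The polynomial $[u]$ is the sum of the values of all such trees.

**Definition 2.1 (Quotients).** A *context from $u$ to $v$* is a proof-tree rooted at $u$ in which one subtree, rooted at a copy of $v$, has been replaced by a hole of value $1$. The *quotient* $[u:v]$ is the sum of the values of all contexts from $u$ to $v$.

We also allow $v=\bot$, meaning that there is no hole. Thus $[u:\bot]=[u]$, and we set $\operatorname{Var}(\bot)=0$.

This is a variant of the quotients of [VSBR83, KOS19] in which the hole may lie on any path.

**Observation 2.2.** *If $C$ has size $s\ge2$, then all its quotients are computed at gates of one circuit $C'$ of size at most $4s^2$.*

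*Proof.* Start with $C$ and the constants $0$ and $1$. For a gate $v$ we have $[v:v]=1$. For $u\ne v$, the quotient $[u:v]$ is

- $0$, if $u$ is a leaf;
- $[u_1:v]+[u_2:v]$, if $u=u_1+u_2$;
- $[u_1:v][u_2]+[u_1][u_2:v]$, if $u=u_1\times u_2$.

This uses at most $s+2+3s^2\le4s^2$ gates. ∎

Suppose the variables are partitioned into blocks. For a polynomial $g$ and a set $J$ of blocks, let $g_J$ be the part of $g$ that has degree one in each block of $J$ and degree zero in all other blocks. We identify $g_J$ with its coefficient tensor, which has one index for each block in $J$. Then

$$\Big(\prod_{a=1}^r g_a\Big)_J=\sum_{\varphi:J\to[r]}\ \prod_{a=1}^r(g_a)_{\varphi^{-1}(a)}.\tag{1}$$

### 2.2 Euclidean prices

A *placed tensor* is a tensor over $\mathbb F$ together with a point of $\mathbb R^m$, called a *site*, for each of its indices. Indices at the same site are read as one index, and indices with only one value may be added or dropped. A *local map* is a linear map applied to the whole space at one site.

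For a finite nonempty set $S\subset\mathbb R^m$, put

$$\delta(S)=\sqrt{2\pi}\;\mathbb E\max_{y\in S}\langle \xi,y\rangle,$$

where $\xi$ is a standard Gaussian vector. We have $\delta(\{y,z\})=|y-z|$. The usual bound $\sqrt{2\ln|S|}$ on the expected maximum gives

$$\delta(S)\le3\sqrt{\log|S|}\qquad\text{when $S$ lies in the unit ball.}\tag{2}$$

A *shared label* of dimension $Q$ on $S$ is the tensor $\sum_{a=1}^Q e_a^{\otimes S}$, with one index at each point of $S$. A shared label with two indices is a *wire*.

**Theorem 2.3 (Euclidean pricing [OAI26]; see [Raz26, Section 4, Theorems 1 and 2]).** *For every field and every $m$, there is a function $H$ from placed tensors in $\mathbb R^m$ to $[0,\infty)\cup\{-\infty\}$, with $H(0)=-\infty$, that has the following properties.*

- **(P1)** $H(T\otimes T')=H(T)+H(T')$.
- **(P2)** *Local maps do not increase $H$.*
- **(P3)** *A shared label of dimension $Q$ on $S$ has price $\delta(S)\log Q$. In particular, a wire from $y$ to $z$ has price $|y-z|\log Q$.*
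- **(P4)** *If $T_1,\dots,T_R$ have the same format and placement, with set of sites $S$, then*
$$H(T_1+\dots+T_R)\le\max_iH(T_i)+\delta(S)\log R.$$

**Observation 2.4.** *Suppose that, on the support of a nonzero tensor $T$, the index at each site $y$ takes at most $Q_y$ values. Then $H(T)\le\sum_y|y|\log Q_y$.*

*Proof.* Join each site to the origin by a wire carrying the values that occur at that site. At the origin, apply the linear functional whose coefficients are the entries of $T$. The result is $T$, so the bound follows from (P1)–(P3). ∎

## 3 Cutting proof-trees

We need two depth reductions. The first is a weighted form of the decomposition in [KOS19], and the second is the usual decomposition by degree [VSBR83, Tav15]. One argument proves both.

Fix weights $\mu_x\in[0,1]$ on the variables. For a nonnegative vector $V$, write $\|V\|=\sum_x\mu_xV_x$.

**Lemma 3.1.** *Let $g$ be a gate of a circuit.*

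*(a) Let $t>1$. Then $[g]$ is a sum of products $\prod_a[u_a:v_a]$, each with at most $1+4\|\operatorname{Var}(g)\|/t$ factors. In each product, the vectors $V_a=\operatorname{Var}(u_a)-\operatorname{Var}(v_a)$ satisfy*

$$V_a\ge0,\qquad\|V_a\|<t,\qquad\sum_aV_a\le\operatorname{Var}(g),$$

*and $[u_a:v_a]$ involves only variables in the support of $V_a$.*

*(b) Let $\ell\ge2$ and $e\ge0$. Then the degree-$e$ part of $[g]$ is a sum of products with at most $1+4e/\ell$ factors. Each factor is a homogeneous part of a quotient and has degree less than $\ell$.*

*Proof.* We first give weights to the nodes of a proof-tree.

For (a), assign the vector $\operatorname{Var}(u)$ to a leaf $u$ and the zero vector to a product node. To a sum node $u$ with chosen child $u'$, assign $\operatorname{Var}(u)-\operatorname{Var}(u')$. These vectors are nonnegative. By telescoping, their total over any context from $u$ to $v$ is $\operatorname{Var}(u)-\operatorname{Var}(v)$. In particular, every variable at a leaf of that context lies in the support of this difference. The weight of a node is $\|\cdot\|$ of its vector.

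For (b), put $t=\ell$. Give weight one to each variable leaf and weight zero to all other nodes, and consider only proof-trees of total weight $e$.

In both cases, the *level* of a node is $\lfloor W/t\rfloor$, where $W$ is the total weight of its subtree. Leaves have level zero. *Mark* an internal node if its level is greater than the level of each of its children. Deleting the marked nodes leaves connected components, which we call *pieces*.

*Each piece is a context of weight less than $t$.* If the top node of a piece has level zero, the piece is the entire subtree below that node. Otherwise, let the top node have level $j\ge1$. It is unmarked, so it has a child of level $j$. The subtree of its other child, if there is one, then has weight less than $t$. Following children of level $j$, we eventually reach a marked node of level $j$. This node is the only hole of the piece. The top and the hole have the same level, so the piece has weight less than $t$.

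*There are few pieces.* We claim that a subtree whose root has level $j\ge1$ contains at most $2j-1$ marked nodes. Use induction on the subtree. If the root is unmarked, only its child of level $j$ contributes. If it is marked, the levels of its children are less than $j$ and sum to at most $j$. When two, one or none of these levels are positive, the count is at most $2j-1$, $2j-2$ or $1$, respectively.

The top of each piece is either the root or a child of a marked node. So a tree of total weight $W$ has at most $1+4W/t$ pieces.

*The sum over proof-trees factors.* Replace each piece by an arbitrary context with the same top gate, hole gate and weight. This preserves the subtree weights at the marked nodes and at their children, so the marked nodes stay marked.

No node of a new context is marked. Indeed, the nodes on the path to its hole all have the level of the hole, and its other nodes have level zero. The new contexts are therefore exactly the pieces of the new tree.

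It follows that these replacements partition the proof-trees into classes, each of which is a Cartesian product of sets of contexts. Summing over a class gives a product of quotients in (a), where the weight of a context is determined by its two gates. In (b), it gives a product of homogeneous parts of quotients. Finally, $\sum_aV_a\le\operatorname{Var}(g)$ in (a) because the pieces are disjoint. ∎

## 4 Restricting to random chains

The next three sections prove the following proposition.

**Proposition 4.1.** *There is an absolute constant $m_0$ for which the following holds. Let $B\ge4$, $m\ge m_0$, $\ell\ge2$, $q\ge2$ and $n\ge mq^B$ be integers. Put $c=2B+1$, $d=cm$ and $L=\log q$. Suppose that*

$$30kc\log s\le m^{1-3/B},\tag{3}$$

$$(9\log s)^2\le\frac{\ell L^2}{40c},\tag{4}$$

$$L\ge128c^2\ell\sqrt{\log\ell}\,\log d.\tag{5}$$

*Then no multi-$k$-ic circuit of size $s$ computes $D_{m,n,4B+1}$.*

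Assume that $C$ is such a circuit. Its output depends on at least $n$ variables, so $\log s\ge L\ge\ell$. Also, (3) gives $k\le m$.

### 4.1 Chains and their price

Define $b_0,\dots,b_c$ by

$$b_{2i}=i,\qquad b_{2i+1}=B-i\qquad(0\le i\le B).$$

Then $b_0=b_c=0$. For $j\in[c]$ and $i\in[m]$, the *block* $X_{j,i}$ is a $q^{b_{j-1}}\times q^{b_j}$ matrix of variables. There are $d$ blocks. Call a block odd or even according to the parity of its layer $j$. A block $p$ has a set $X_p$ of $q^{w_p}$ variables, where

$$w_p=B\ \text{ for odd }p,\qquad w_p=B+1\ \text{ for even }p.$$

There are $4B+1=2c-1$ matrices $Y_j$. By setting entries to zero, restrict $Y_{2j-1}$ to the block-diagonal matrix with blocks $X_{j,1},\dots,X_{j,m}$, padded with zeros. The blocks fit because $n\ge mq^B$.

Now let $\pi=(\pi_1,\dots,\pi_c)$ be permutations of $[m]$. For $j<c$, set $Y_{2j}$ to the constant matrix that has an identity matrix of order $q^{b_j}$ in each block position $(\pi_j(i),\pi_{j+1}(i))$ and zeros elsewhere. The product of all the matrices then has one nonzero entry in each row and column. Its determinant is

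$$T=\pm\prod_{i=1}^mX_{1,\pi_1(i)}X_{2,\pi_2(i)}\cdots X_{c,\pi_c(i)}.$$

The $c$ blocks in the $i$th factor form the $i$th *chain*. Let $C_\pi$ be the restricted circuit. Its graph and its $\operatorname{Var}$ vectors, taken over the block variables, do not depend on $\pi$.

Place each block $p$ of chain $i$ at the site $y_p\in\mathbb R^m$, where $y_p=-e_i$ if $p$ is odd and $y_p=e_i$ if $p$ is even.

Each summation index in the matrix product of a chain occurs in exactly one odd block and one even block. The chain is therefore a wire from $-e_i$ to $e_i$ of dimension $q^{b_1+\dots+b_{c-1}}=q^{B(B+1)}$. By (P1) and (P3),

$$H(T)=H_0:=2mB(B+1)L=L\sum_pw_p.\tag{6}$$

### 4.2 Choosing the chains

Give each variable in $X_p$ the weight $1/|X_p|$, so that the output gate has $\|\operatorname{Var}\|\le kd$. Set

$$t=\tfrac12m^{1-3/B},\qquad r=\lfloor1+4kd/t\rfloor.$$

By (3), we have $t>1$ and

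$$r\le\frac{5kd}{t}=10kc\,m^{3/B}\le\frac{m}{3\log s}\le\frac d\ell.\tag{7}$$

Let $\mathcal T$ be the set of all lists $\tau=((u_a,v_a))_a$ of length at most $r$ whose vectors $V_a=\operatorname{Var}(u_a)-\operatorname{Var}(v_a)$ satisfy $V_a\ge0$, $\|V_a\|<t$ and $\sum_aV_a\le(k,\dots,k)$. This set does not depend on $\pi$, and

$$|\mathcal T|\le(s^2+s+1)^r\le s^{3r}\le2^m.\tag{8}$$

Fix $\tau\in\mathcal T$. Let $S_a$ be the support of $V_a$, and let $\beta_a(p)=|S_a\cap X_p|/|X_p|$. The conditions on $\tau$ give

$$\sum_p\beta_a(p)<t\quad\text{for each }a,\qquad\sum_a\beta_a(p)\le k\quad\text{for each }p.\tag{9}$$

**Definition 4.2.** Chain $i$ is *sparse for $\tau$* if

$$\rho_{\tau,i}:=\sum_a\ \prod_{p\text{ odd in chain }i}\beta_a(p)\le\frac1m.$$

Otherwise it is *dense for $\tau$*.

The number $\rho_{\tau,i}$ is an upper bound on the fraction of index values at $-e_i$ whose variables all lie in a single set $S_a$.

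**Lemma 4.3.** *There is a choice of $\pi$ such that, for every $\tau\in\mathcal T$, fewer than $m/4$ chains are dense.*

*Proof.* Choose the permutations independently and uniformly. Fix $\tau$ and a set of $\lceil m/4\rceil$ chains, and reveal these chains one at a time.

At each step, at least $m/2$ blocks of every layer are still unused. Condition on the earlier chains and on the first block $p_1$ of the current chain $i$. Its other $B$ odd blocks are independent and uniform among the unused blocks of their layers. By (9),

$$\mathbb E\,\rho_{\tau,i}\le\sum_a\beta_a(p_1)\left(\frac{2t}{m}\right)^B\le km^{-3}\le m^{-2}.$$

By Markov's inequality, the conditional probability that the chain is dense is at most $1/m$. Hence all the selected chains are dense with probability at most $m^{-m/4}$.

By (8), there are at most $4^m$ choices of $\tau$ and the selected set. The union bound is less than one for $m>256$. ∎

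Fix such a $\pi$ from now on. Applying Lemma 3.1(a) to $C_\pi$ and then using (1), we get

$$T=\sum_{\tau\in\mathcal T}\lambda_\tau\sum_\varphi\ \prod_a[u_a:v_a]_{\varphi^{-1}(a)}.\tag{10}$$

Here $\lambda_\tau\in\mathbb F$, and $\varphi$ ranges over all assignments of the $d$ blocks to the factors of $\tau$.

A chain is *whole* under $\varphi$ if $\varphi$ is constant on it, and *broken* otherwise. Split (10) as

$$T=T_{\rm whole}+T_{\rm broken},$$

where $T_{\rm whole}$ consists of the terms with at least $m/2$ whole chains.

## 5 Terms with many whole chains

**Lemma 5.1.** $H(T_{\rm whole})\le H_0-m$.

*Proof.* For a term $(\tau,\varphi)$ of $T_{\rm whole}$, let $I$ be the set of chains that are both whole under $\varphi$ and sparse for $\tau$. Lemma 4.3 gives $|I|\ge m/4$. Let $T_{\tau,I}$ be the sum of the terms with given $\tau$ and $I$. By (8), there are at most $4^m$ such sums.

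Consider a monomial of $T_{\tau,I}$ and a chain $i\in I$. All the variables that this monomial takes from chain $i$ come from one factor, so they lie in one of the sets $S_a$. The index at $-e_i$ therefore takes at most

$$\rho_{\tau,i}\,q^{B(B+1)}\le q^{B(B+1)}/m$$

values on the support of $T_{\tau,I}$. Every other site has at most $q^{B(B+1)}$ index values. Observation 2.4 gives

$$H(T_{\tau,I})\le H_0-\tfrac m4\log m.$$

There are $2m$ sites, so (P4) and (2) yield

$$H(T_{\rm whole})\le H_0-\tfrac m4\log m+6m\sqrt{\log(2m)}.$$

This is at most $H_0-m$ once $m_0$ is large enough. ∎

## 6 Terms with many broken chains

### 6.1 Cutting a second time

Call a partition $\mathcal P$ of the $d$ blocks *admissible* if

- each part has fewer than $\ell$ blocks;
- there are at most $5d/\ell$ parts;
- at least $m/2$ chains meet two or more parts.

**Lemma 6.1.** *For each nonempty set $J$ of fewer than $\ell$ blocks, there is a space $\mathcal A_J$ of tensors on $J$, of dimension at most $s^9$, such that*

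$$T_{\rm broken}=\sum_{\mathcal P\text{ admissible}}T_{\mathcal P}\qquad\text{for some }T_{\mathcal P}\in\bigotimes_{J\in\mathcal P}\mathcal A_J.$$

*Proof.* Let $C'$ be the circuit obtained from $C_\pi$ by Observation 2.2. Let $\mathcal A_J$ be spanned by the tensors $g_J$, where $g$ ranges over the quotients of $C'$. There are at most $4s^2(4s^2+1)\le s^9$ such quotients.

Take a term $(\tau,\varphi)$ of $T_{\rm broken}$ and put $J_a=\varphi^{-1}(a)$. The polynomial $[u_a:v_a]$ is computed at a gate of $C'$. Apply Lemma 3.1(b) to this gate with $e=|J_a|$, and then apply (1). This expresses $[u_a:v_a]_{J_a}$ as a linear combination of products of members of the spaces $\mathcal A_J$. Each product corresponds to a partition of $J_a$ into at most $1+4|J_a|/\ell$ parts of size less than $\ell$. Factors of degree zero contribute only scalars.

Multiplying over $a$ gives partitions of all the blocks. By (7), they have at most $r+4d/\ell\le5d/\ell$ parts. They refine the partition defined by $\varphi$, so every broken chain meets at least two parts. Hence they are admissible. ∎

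### 6.2 Moving the pieces

For a set $J$ of fewer than $\ell$ blocks, define its *imbalance*

$$P_J=\sum_{p\in J}w_py_p\in\mathbb Z^m.$$

Let $\kappa_J$ be the number of nonzero coordinates of $P_J$. Put

$$\eta=\frac1{c\ell},\qquad z_J=\eta\operatorname{sgn}(P_J),\qquad\sigma=9\log s,$$

where the sign is taken coordinatewise. Thus $|z_J|=\eta\sqrt{\kappa_J}$.

We will produce a member of $\mathcal A_J$ at the point $z_J$. This takes a wire of dimension $s^9$ from the origin and a wire to each block of $J$. The total price of these wires is

$$\operatorname{cost}(J)=\sigma|z_J|+L\sum_{p\in J}w_p|y_p-z_J|.$$

**Lemma 6.2.** *Every admissible partition $\mathcal P$ satisfies*

$$\sum_{J\in\mathcal P}\operatorname{cost}(J)\le H_0-\frac{mL}{8c\ell}.$$

*Proof.* Suppose that $J$ contains $a$ even blocks and $a'$ odd blocks of chain $i$, where $0\le a\le B$ and $0\le a'\le B+1$. The $i$th coordinate of $P_J$ is $a(B+1)-a'B$. Since $B$ and $B+1$ are coprime, it vanishes only for $(a,a')=(0,0)$ and $(a,a')=(B,B+1)$.

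A chain that meets several parts therefore contributes a nonzero coordinate to each of them. By admissibility,

$$\sum_{J\in\mathcal P}\kappa_J\ge m.\tag{11}$$

For a unit vector $y$, we have $|y-z|\le1-\langle y,z\rangle+|z|^2/2$. Write $w(J)=\sum_{p\in J}w_p$, which is at most $c\ell=1/\eta$. Since $P_J$ is integral, $\langle P_J,z_J\rangle\ge\eta\kappa_J$. Hence

$$\sum_{p\in J}w_p|y_p-z_J|\le w(J)-\eta\kappa_J+\tfrac12w(J)\eta^2\kappa_J\le w(J)-\tfrac12\eta\kappa_J.$$

The AM–GM inequality gives $\sigma\sqrt{\kappa_J}\le L\kappa_J/4+\sigma^2/L$. Consequently,

$$\operatorname{cost}(J)\le Lw(J)-\frac{\eta L\kappa_J}{4}+\frac{\eta\sigma^2}{L}.$$

Sum over the at most $5cm/\ell$ parts. Using (6), (11) and (4), the total is at most

$$H_0-\frac{\eta Lm}{4}+\frac{5cm}{\ell}\cdot\frac{\eta\ell L}{40c}=H_0-\frac{\eta Lm}{8}.\qquad∎$$

### 6.3 Summing over the partitions

Applying (P4) directly to the sum over partitions would cost $O(d\log^{3/2}d)$, which is too much to reach every $k=n^{o(1)}$. Instead, we take a tensor power and group its terms by type. The information that a part $J$ is in use then has to reach only the origin and the sites of $J$.

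**Lemma 6.3.** *We have*

$$H(T_{\rm broken})\le H_0-\frac{mL}{8c\ell}+15d\sqrt{\log\ell}\,\log d\le H_0-m.$$

*Proof.* The second inequality follows from (5), which gives $mL/(8c\ell)\ge16d\sqrt{\log\ell}\log d$.

For the first inequality, we may assume $T_{\rm broken}\ne0$. Let $M\le d^{\ell-1}$ be the number of nonempty sets $J$ of fewer than $\ell$ blocks. Fix a spanning list $(A_{J,\alpha})_{\alpha\in[s^9]}$ of each $\mathcal A_J$, and write

$$T_{\mathcal P}=\sum_{\alpha:\mathcal P\to[s^9]}\lambda_{\mathcal P}(\alpha)\bigotimes_{J\in\mathcal P}A_{J,\alpha(J)}.$$

Take $N$ copies of $T_{\rm broken}$, all with the same placement. Their tensor product is the sum of the tensors $T_{\mathcal P_1}\otimes\cdots\otimes T_{\mathcal P_N}$ over all sequences of admissible partitions. The *type* of such a sequence is the vector of counts

$$N_J=|\{\nu:J\in\mathcal P_\nu\}|.$$

There are at most $(N+1)^M$ types. Fix a type that occurs, and let $U$ be the sum of its terms.

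Start with the tensor product of the following objects, over all $J$ with $N_J>0$:

- a label shared by the sites $\{0\}\cup\{y_p:p\in J\}$, whose values are the sets $I_J\subseteq[N]$ of size $N_J$;
- a wire from $0$ to $z_J$, carrying a tuple in $[s^9]^{N_J}$;
- for each $p\in J$, a wire from $z_J$ to $y_p$, carrying a tuple in $X_p^{N_J}$.

The $j$th entry of each tuple belongs to the copy whose number is the $j$th smallest element of $I_J$. We apply three kinds of local maps, which we define on basis vectors.

1. *At the origin*, form $\mathcal P_\nu=\{J:\nu\in I_J\}$ for each $\nu\in[N]$. If all of these are admissible partitions, the tuples specify maps $\alpha_\nu:\mathcal P_\nu\to[s^9]$, and we output the scalar $\prod_\nu\lambda_{\mathcal P_\nu}(\alpha_\nu)$. Otherwise we output zero.

2. *At $z_J$*, read the tuple $(\alpha_j)_j$ and the tuples $(x_{p,j})_j$ for $p\in J$. Output the scalar $\prod_jA_{J,\alpha_j}\big((x_{p,j})_{p\in J}\big)$.

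3. *At $y_p$*, check that the sets $I_J$ with $J\ni p$ partition $[N]$. If they do, interleave the tuples for $p$ accordingly and output the resulting basis vector, indexed by $X_p^N$. Otherwise output zero. Blocks at the same site read the same copies of the labels.

If several of these points coincide, we apply the corresponding maps together.

The surviving values of the labels correspond bijectively to the sequences of the chosen type. For each such sequence, summing over the values on the wires gives $T_{\mathcal P_1}\otimes\cdots\otimes T_{\mathcal P_N}$. So the resulting tensor is $U$.

Each label is shared by at most $\ell$ points of the unit ball. By (P1)–(P3) and (2),

$$H(U)\le\sum_JN_J\operatorname{cost}(J)+3\sqrt{\log\ell}\,\sum_J\log\binom N{N_J}.$$

The first sum is the total cost of $N$ admissible partitions, which Lemma 6.2 bounds. For the second sum, let $K=\sum_JN_J$, so that $N\le K\le5dN/\ell$. Then

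$$\sum_J\log\binom N{N_J}\le\log\binom{NM}{K}\le K\log(eM)\le K\ell\log d\le5dN\log d.$$

Finally, apply (P4) to the sum over types and (P1) to the tensor power:

$$N\,H(T_{\rm broken})\le N\left(H_0-\frac{mL}{8c\ell}+15d\sqrt{\log\ell}\,\log d\right)+3M\sqrt{\log(2m)}\,\log(N+1).$$

Divide by $N$ and let $N\to\infty$. ∎

*Proof of Proposition 4.1.* By (6), (P4), and Lemmas 5.1 and 6.3,

$$H_0=H(T_{\rm whole}+T_{\rm broken})\le H_0-m+3\sqrt{\log(2m)}<H_0.$$

This is a contradiction. ∎

## 7 Proofs of the main theorems

*Proof of Theorem 1.6.* Let $s$ be the size of the circuit, so $s\ge n\ge2$. Put

$$c=2B+1,\qquad\Lambda=\frac{\log n}{\log m},\qquad A=\frac{\Lambda}{256c^3}.$$

Let $A_0$ be a sufficiently large absolute constant, and take $\gamma$ sufficiently small. Three cases are immediate.

- If $m<m_0$, the first expression in the minimum is at most $2$.
- If (3) fails, then $s$ exceeds the first expression.
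- If $A<A_0$, the second expression is at most $n$.

In the remaining case, set $q=\lfloor(n/m)^{1/B}\rfloor$ and $\ell=\lfloor A^{0.98}\rfloor$. Since $A\ge A_0$, we have $\ell\ge2$, $\ell\sqrt{\log\ell}\le A$, and

$$L=\log q\ge\frac{\log n}{c}=256c^2A\log m.$$

Condition (3) implies $c\le m$, so $\log(cm)\le2\log m$. Thus (5) holds. By Proposition 4.1, condition (4) must fail. This gives

$$\log s\ge\frac{L}{9}\sqrt{\frac{\ell}{40c}}=\Omega\left(\frac{\Lambda^{0.49}}{c^{2.97}}\log n\right),$$

which implies the second bound. ∎

The upper bound in the hierarchy is elementary.

**Observation 7.1.** *The polynomial $D_{m,n,h}$ has a multi-$m$-ic circuit of size $\mathrm{poly}(n,h)$.*

*Proof.* Multiplying the matrices from left to right computes all entries of $Y_1\cdots Y_h$ by a syntactically multilinear circuit. Feed these entries into a polynomial-size division-free circuit for the $m\times m$ determinant [Ber84], made syntactically homogeneous in the standard way. By induction, a gate of degree $e$ in the determinant circuit has formal degree at most $e$ in each original variable. ∎

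*Proof of Theorem 1.3.* In both cases we use $D_{m,n,4B+1}$. The upper bound is Observation 7.1, and we evaluate the two expressions in Theorem 1.6.

For part 1, take $B=\lceil\log m\rceil=O((\log n)^{1/10})$. Then $m^{1-3/B}\ge m/8$, so the first expression is $2^{\Omega((\log n)^{1.9})}$. The exponent of $n$ in the second expression is

$$\Omega\left(\frac{(\log n)^{0.49}}{(\log m)^{3.49}}\right)=\Omega\big((\log n)^{0.141}\big).$$

Both expressions exceed $n^{(\log n)^{1/8}}$ for large $n$.

For part 2, take a constant $B\ge4$ with $(1+\varepsilon)(1-3/B)\ge1$. The first expression is $2^{\Omega(\log^2n)}$. The second is $n^{\omega(1)}$ because $m=n^{o(1)}$. ∎

*Proof of Theorem 1.4.* Take $B=18$ and $m=\lceil(\log n)^{1.8}\rceil$, and use $D_{m,n,73}$. For $k=1$, the two expressions in Theorem 1.6 are

$$2^{\Omega((\log n)^{1.5})}\qquad\text{and}\qquad n^{\Omega((\log n/\log\log n)^{0.49})}.$$

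This proves the lower bound.

Each entry of $Y_1\cdots Y_{73}$ has a $\Sigma\Pi$ circuit of size $\mathrm{poly}(n)$. The $m\times m$ determinant has a $\Sigma\Pi\Sigma\Pi$ circuit of size $2^{O(\sqrt m\log m)}$ over every field [Tav15]. In characteristic zero, it has a $\Sigma\Pi\Sigma$ circuit within the same bound [GKKS16]. For our choice of $m$, this size is $n^{o(1)}$.

Composing the circuits gives depth $6$ in general. In characteristic zero, merging the two adjacent sum layers gives depth $4$. ∎

*Proof of Theorem 1.5.* Consider a block matrix whose block rows and columns are indexed by $0,\dots,h-1$, with sizes $m,n',\dots,n'$. Put $Y_j$ in position $(j-1,\,j\bmod h)$ for $1\le j\le h$. Put identity matrices in the diagonal positions $1,\dots,h-1$, and zeros elsewhere.

Taking the Schur complement of the lower right unitriangular part shows that the determinant is $\pm D_{m,n',h}$. Each variable occurs in exactly one entry. Hence, whenever $n\ge hn'$, a multi-$k$-ic circuit for the $n\times n$ determinant gives a multi-$k$-ic circuit for $D_{m,n',h}$ with at most two more gates.

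Take $B=4$, $h=17$, $n'=\lfloor n/17\rfloor$ and $m=\lceil(k\log^2n)^4\rceil$. If $m>n'$, then $\log n/\log(k\log n)=O(1)$, and the trivial bound $n^2$ suffices. Otherwise, Theorem 1.6 applies. Its first expression is $n^{\Omega(\log n)}$. Its second gives the claimed bound, since $\log m=O(\log(k\log n))$. ∎

## 8 Open problems

The main remaining problem is to prove an exponential lower bound for syntactically multilinear circuits. The depth-$4$ bound $n^{\omega(\sqrt{n/\log n})}$ proposed in [KOS19] is a natural first step. Our argument stops short for a concrete reason. Condition (4) needs pieces of degree at least about $(\log s/\log n)^2$, while condition (5) can pay for the choice of pieces only when their degree is below $\log n$.

It would also be interesting to sharpen the hierarchy at both ends. Is there a multilinear polynomial that has polynomial-size multi-$2$-ic circuits but no polynomial-size syntactically multilinear circuits? Can the exponent $\varepsilon$ in Theorem 1.5 be made independent of $C$?
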